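\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue,
            urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cl}[1]{\langle #1\rangle}
\DeclareMathOperator{\IMG}{IMG}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Rist}{Rist}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cost}{cost}

\title{PCF maps with non-amenable monodromy}
\author{Claude}
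\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the iterated monodromy group of a post-critically finite
endomorphism of $\PP^N$, $N\geq2$, is non-amenable whenever the iterates
have bounded local degree and the correspondences between their sheets
move enough of the postcritical divisor. For Dupont's map of $\PP^2$ with
even exponent $d$, the group is amenable only when $d=2$. These groups are
contracting and contain no non-abelian free subgroup.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

%% -------------------------------------------------------
\section{Introduction}
\label{sec:intro}
%% -------------------------------------------------------

Let $f\colon\PP^N\to\PP^N$ be an endomorphism of degree $d\geq2$ over
$\CC$. It is \emph{post-critically finite} (PCF) when the forward images
of its critical locus make up a divisor $D$. Every iterate of $f$ is then
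an unramified cover over $U=\PP^N\smallsetminus D$, so $\pi_1(U)$ acts on
the tree of iterated preimages of a point. The image of this action is the
\emph{iterated monodromy group} $\IMG(f)$. It is the basic combinatorial
invariant of $f$, and its closure is the geometric Galois group of the
tower of preimage fields.

Much of the theory of PCF rational functions is now known in every
dimension. PCF maps are PCF all the way down \cite{DLTW26}, their Fatou
sets consist of superattracting basins \cite{SZ26}, and their nonzero
multipliers are repelling \cite{Le26, SZ26}. One can ask whether the groups
also behave as they do in dimension one. There $\IMG(f)$ is amenable for
every PCF polynomial \cite{BV05, BKN10}, and for every PCF rational
function whose Julia set is not the whole sphere \cite{MNZ23}. Whether
iterated monodromy groups are always amenable has been asked since they
were introduced; see the introduction of \cite{MNZ23}.

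Our main result is that from dimension two on, the complex geometry forces
the opposite behaviour.

\begin{theorem}[= Theorem~\ref{thm:general}]
\label{thm:A}
Let $N\geq2$, and let $f$ be a separating PCF endomorphism of $\PP^N$ with
bounded ramification. Then $\IMG(f)$ is not amenable. It is contracting
and contains no non-abelian free subgroup.
\end{theorem}

Here \emph{bounded ramification} means that the local degrees of all the
iterates have a common bound. \emph{Separating}
(Definition~\ref{def:separating}) is a condition on a single iterate.
Roughly, it asks that one of two preimages of a moving point can be
steered into $D$ while the other stays outside. It fails for Latt\`es
maps, and it can be checked by hand in the following family.

\begin{theorem}[= Corollary~\ref{cor:dupont}]
\label{thm:B}
For even $d\geq2$ let
\[
\varphi_d([x:y:z])=[(-x+y+z)^d:(x-y+z)^d:(x+y-z)^d].
\]
Then $\IMG(\varphi_d)$ is amenable if and only if $d=2$.
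\end{theorem}

Up to a cyclic permutation of the coordinates, $\varphi_2$ is the map of
Dupont that serves as an example in \cite{BIJ17} and \cite{DLTW26}. The
theorem yields PCF endomorphisms with non-amenable monodromy on every
$\PP^N$ with $N\geq2$ (Corollary~\ref{cor:all-N}).

The proof divides into a geometric half and a probabilistic half. The
geometric half is Theorem~\ref{thm:bounding}. Put any weight of
$\ell^2$-norm one on a deep level of the tree. We find a vertex $y$, and
words that act only below $y$ and reproduce the generators of $\IMG(f)$
there, such that the paths traced by $y$ under these words have very small
total weight. The paths are drawn on a single line of $\PP^N$, chosen by
Crofton's formula and a length--area argument. The probabilistic half is
Theorem~\ref{thm:halving}. Given an almost invariant measure on the group,
we reveal the sections of a random element one at a time. The words just
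constructed show that one of the resulting conditional laws is twice as
close to invariant, and its support is no larger. This cannot go on
forever in an infinite group.

The hypothesis $N\geq2$ enters only in the area bound~\eqref{eq:area}: a
typical line meets an exponentially small part of each level. For $N=1$
the only line is the whole space.

We do not claim that the criterion is necessary. It also does not apply to
maps with a periodic critical point, and we leave the Belk--Koch map
\cite{BK10} undecided.

\subsection{Relation to the literature}

Iterated monodromy groups and their contraction theory are due to
Nekrashevych \cite{Nek05}, who also proved that contracting groups have no
non-abelian free subgroups \cite{Nek10}. In higher dimension these groups
were computed for particular maps by Belk and Koch \cite{BK10},
Nekrashevych \cite{Nek12} and Bowman \cite{Bow21}. The closest earlier
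theorem is that of Matte Bon, Nekrashevych and Zheng
\cite[Theorem~1.1]{MNZ23}: a finitely generated contracting group is
amenable if its limit space has conformal dimension less than two. They
use small capacities in the Schreier graphs to prove amenability, and we
use large ones to disprove it.

Several ingredients have antecedents. Comparing a measure with its own
sections is the method of Bartholdi and Vir\'ag \cite{BV05} and
Kaimanovich \cite{Kai05}, used there for the opposite conclusion. Averaging
over many disjoint self-similar copies in order to contradict F\o lner's
condition is the idea behind the recent proof that Thompson's group $F$ is
not amenable \cite{Ope26, KL26}. The identity~\eqref{eq:chain} is the
chain rule for Hellinger affinity. Lemma~\ref{lem:shrinking} is a
quantitative form of results of Ueda \cite{Ued98}, see also Jonsson
\cite{Jon98}, and its proof follows Ueda's method.

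Section~\ref{sec:defs} contains the definitions and
Section~\ref{sec:examples} the examples. Section~\ref{sec:prelim} collects
three lemmas, Section~\ref{sec:bounding} proves the bounding theorem, and
Sections~\ref{sec:measures} and~\ref{sec:general} deduce
Theorems~\ref{thm:A} and~\ref{thm:B}.

\subsection{Conventions}

Distances and lengths on $\PP^N$ refer to the Fubini--Study form $\omega$,
normalized so that lines have area one. Paths are composed from right to
left. The derived series of a group $K$ is $K,K',K^{(2)},\dots$.

Let $E\subset\PP^N$ be a hypersurface. A \emph{meridian} of a component
$H$ of $E$ is a loop in $\PP^N\smallsetminus E$ that runs to a small disc
transverse to $H$ at a smooth point of $E$, goes once around it, and
returns the same way. We use the following classical facts
\cite[Chapter~4]{Dim92}. All meridians of $H$ are conjugate. Putting back
some components of $E$ induces a surjection of fundamental groups, whose
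kernel is normally generated by their meridians. If a line $\ell$ meets
$E$ transversally at smooth points, then
$\pi_1(\ell\smallsetminus E)\to\pi_1(\PP^N\smallsetminus E)$ is onto. The
complement of lines in general position in $\PP^2$ has abelian fundamental
group.

\subsection{Software and AI discussion}

This manuscript was written by an AI model. No step depends on a machine
computation, and the proofs have not been formalized.

%% -------------------------------------------------------
\section{Monodromy, sections and deck correspondences}
\label{sec:defs}
%% -------------------------------------------------------

Let $f$ be a PCF endomorphism of $\PP^N$ with postcritical divisor $D$,
and put $U_n=f^{-n}(U)$. Since $f(D)\subseteq D$ we have
$U_{n+1}\subseteq U_n\subseteq U$. Fix $o\in U$. The sets $T_n=f^{-n}(o)$
are the levels of a rooted tree, in which the parent of $x$ is $f(x)$. The
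group $\pi=\pi_1(U,o)$ acts on the tree by lifting paths, and
$G=\IMG(f)$ is its image. As $U_n$ is connected, $G$ is transitive on each
level. In particular $G$ is infinite.

For each $b\in U$ choose a path $\lambda_b$ in $U$ from $o$ to $b$, with
$\lambda_o$ constant; we make a specific choice in
Section~\ref{sec:prelim}. For a path $\beta$ in $U$ from $b$ to $b'$, let
$\cl{\beta}\in G$ be the class of $\lambda_{b'}^{-1}\beta\lambda_b$. If a
loop $\gamma$ represents $g\in G$, and $\gamma_x$ is its lift by $f^n$
starting at $x\in T_n$, then $g|_x=\cl{\gamma_x}$ is the \emph{section} of
$g$ at $x$. It describes the action of $g$ on the descendants of $x$
\cite[Chapter~5]{Nek05}. Thus $g$ is determined by its action on $T_n$ and
its sections there, and
\[
(gh)|_x=g|_{hx}\,h|_x .
\]

A \emph{restriction} at $x$ is a homomorphism $\Stab(x)\to G$ of the form
$g\mapsto a\,g|_x\,a^{-1}$ with $a\in G$. Restrictions are onto, because
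$\pi_1(U_n)\to\pi_1(U)$ is onto. A composite of restrictions, on its
natural domain, is a restriction at a deeper vertex. When we write
$\psi(g)$ we assert that $g$ is in the domain of $\psi$, and for a subgroup
$K$ we write $\psi(K)$ for the image of its intersection with the domain.
The \emph{rigid stabilizer} $\Rist(x)$ consists of the elements that move
only descendants of $x$.

\begin{definition}[Bounded ramification]
\label{def:bounded}
The map $f$ has \emph{bounded ramification} if there is an integer $q$
such that every iterate of $f$ has local degree at most $q$ at every point.
\end{definition}

For $r\geq1$ put
\[
\cW_r=\{(z,z')\in U_r\times U_r:
f^r(z)=f^r(z'),\ f^{r-1}(z)\neq f^{r-1}(z')\}.
\]
The first projection makes $\cW_r$ a covering of $U_r$ of degree less than
$d^{Nr}$.

\begin{definition}[Deck correspondences]
\label{def:deck}
A \emph{deck correspondence} of depth $r$ is a connected component $W$ of
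$\cW_r$.
\begin{enumerate}
\item $W$ is \emph{primitive} if the loops in $U_r$ that are
null-homotopic in $U$ act transitively on a fibre of $W\to U_r$.
\item $W$ \emph{moves} a component $H$ of $D$ if there is a holomorphic map
from a neighbourhood in $\PP^N$ of some point of $H$ into $U$ whose graph
over $U_r$ lies in $W$.
\end{enumerate}
\end{definition}

If $W$ moves $H$, then a small loop around $H$ lifts to a loop in $W$ whose
second coordinate is null-homotopic in $U$.

\begin{definition}[Separating maps]
\label{def:separating}
The map $f$ is \emph{separating} if the following hold for some $r\geq1$.
\begin{enumerate}
\item\label{sep:primitive} Every deck correspondence of depth $r$ is
primitive.
\item\label{sep:abelian} For every deck correspondence $W$ of depth $r$ and
every $k\geq0$, the complement of the union of those components $H$ of $D$
for which $W$ does not move $f^k(H)$ has abelian fundamental group.
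\item\label{sep:all} Every component of $D$ is moved by some deck
correspondence of depth~$r$.
\end{enumerate}
\end{definition}

%% -------------------------------------------------------
\section{Examples}
\label{sec:examples}
%% -------------------------------------------------------

The first example shows that Theorem~\ref{thm:A} needs a hypothesis beyond
bounded ramification. The second illustrates
Definition~\ref{def:separating} for covers with large monodromy. We then
treat the maps $\varphi_d$, which are abelian covers.

\begin{example}[Latt\`es maps]
\label{ex:lattes}
A Latt\`es map is induced by an expanding affine map of $\CC^N$ on the
quotient of $\CC^N$ by a crystallographic group. It has bounded
ramification. The action of $\pi$ on the tree factors through the
crystallographic group, so $\IMG(f)$ is virtually abelian. The map
$\varphi_2$ is a Latt\`es map \cite{Dup03}.
\end{example}

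\begin{example}[Large monodromy]
\label{ex:transitive}
Suppose that $G$ is triply transitive on $T_1$, and that every component of
$D$ is the image of a hypersurface that is neither critical nor contained
in $D$. Then $f$ is separating with $r=1$. Indeed $\cW_1$ is connected, and
the local inverses of $f$ along these hypersurfaces show that it moves
every component of $D$. One of the hypersurfaces lies over a branch
component, and its meridian is null-homotopic in $U$ and permutes the other
sheets nontrivially. A nontrivial normal subgroup of a doubly transitive
group is transitive, so $\cW_1$ is primitive.
\end{example}

\begin{proposition}[Dupont's maps]
\label{prop:dupont}
For even $d\geq4$ the map $f=\varphi_d$ is PCF, has bounded ramification,
and is separating.
\end{proposition}

\begin{proof}
Use coordinates $x_0,x_1,x_2$ and put $u_i=x_0+x_1+x_2-2x_i$, so that
$f=[u_0^d:u_1^d:u_2^d]$. For $(i,j,k)$ a cyclic permutation of $(0,1,2)$
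put
\[
H_i=V(x_i)=V(u_j+u_k),\qquad M_i=V(x_j-x_k)=V(u_j-u_k).
\]
The critical lines $V(u_i)$ map to the $H_i$. As $d$ is even,
$f(H_i)=f(M_i)=M_i$. So $f$ is PCF and $D$ is the union of these six lines.

\emph{Bounded ramification.} From two steps after its first visit to the
critical locus, an orbit stays in $M_0\cup M_1\cup M_2$. If it meets the
critical locus there, its next point lies on some $H_i$ and some $M_j$.
Up to permuting coordinates, that point is $[0:1:1]$ or $[1:0:0]$. We have
\[
[0:1:1]\longmapsto[1:0:0]\longmapsto[1:1:1]\longmapsto[1:1:1],
\]
and only the first of these points is critical. So an orbit visits the
critical locus at most four times, and we may take $q=d^8$.

\emph{The deck correspondences.} The map $f$ is Galois, with group
$\Gamma=\mu_d^3/\mu_d$ acting diagonally on the $u_i$. The inertia group
over $H_i$ consists of the elements that scale only $u_i$, and any two of
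the three inertia groups generate $\Gamma$. The curve $f^{-1}(M_i)$ is the
union of the $d$ lines $u_j=\zeta u_k$, $\zeta\in\mu_d$, of which only
$H_i$ and $M_i$ lie in $D$. An element $\tau\in\Gamma$ permutes these lines
by multiplying $\zeta$ by a root of unity $\tau_i$, and
$\tau_0\tau_1\tau_2=1$. We will use the following observation.
\begin{itemize}
\item[$(*)$] If a line $\Lambda$ is not one of the $H_i$, then
$f^{-1}(\Lambda)$ has a component that is neither critical nor contained
in $D$.
\end{itemize}
For $\Lambda\not\subseteq D$ this follows from $f(D)\subseteq D$, and for
$\Lambda=M_i$ it holds because $d>2$. Take $r=2$. Then $\cW_2$ is the
disjoint union, over $\tau\neq1$, of the principal $\Gamma$-coverings
\[
W_\tau=\{(z,z')\in U_2\times U_2: f(z')=\tau f(z)\}\longrightarrow U_2 .
\]

\emph{Condition~\eqref{sep:primitive}.} Since $\tau\neq1$, at least two of
the $\tau_i$ differ from $1$. For such an $i$, apply $(*)$ to
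$\tau^{-1}(H_i)$. We obtain a curve outside $D$ that $\tau f$ maps onto
$H_i$ without ramification. Its meridian is null-homotopic in $U$ and acts
on the fibre of $W_\tau$ by a generator of the inertia group over $H_i$.
So $W_\tau$ is connected and primitive.

\emph{Conditions~\eqref{sep:abelian} and~\eqref{sep:all}.} Suppose that
$\tau_i\neq-1$, and let $H$ be $H_i$ or $M_i$. Then $(*)$ applies to
$\tau(M_i)$, so there are a noncritical point $p'\in U$ and a point
$p\in H$ with $f(p')=\tau f(p)$. Composing $\tau f$ near $p$ with the local
inverse of $f$ at $p'$ shows that $W_\tau$ moves $H$. For each $i$ there is
a $\tau\neq1$ with $\tau_i=1$, which gives~\eqref{sep:all}. For each $\tau$
there is an $i$ with $\tau_i\neq-1$, since $\tau_0\tau_1\tau_2=1$. Then
$W_\tau$ moves $f^k(H_i)$ and $f^k(M_i)$ for all $k\geq0$. The other four
lines of $D$ are in general position, which gives~\eqref{sep:abelian}.
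\end{proof}

%% -------------------------------------------------------
\section{Preliminary lemmas}
\label{sec:prelim}
%% -------------------------------------------------------

From now on $f$ is PCF with bounded ramification. A Euclidean ball $B$ in
an affine chart is \emph{good} if
$B^0\smallsetminus D\to B\smallsetminus D$ is a homotopy equivalence for
every smaller concentric ball $B^0$. By the conic structure of $D$, all
small balls about a given point are good.

If a connected complex manifold is a finite cover of a good ball $B$,
unramified outside $D$, then it stays connected over every $B^0$. It
therefore has just one point over the centre. In particular every component
$V$ of $f^{-n}(B)$ has degree at most $q$ over $B$.

\begin{lemma}[Exponential shrinking]
\label{lem:shrinking}
There are $\delta_0>0$, $C>0$ and $\theta\in(0,1)$ such that every
connected set $E$ with $\diam f^n(E)\leq\delta_0$ satisfies
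$\diam E\leq C\theta^n$.
\end{lemma}

\begin{proof}
\emph{Step 0: a H\"older estimate.} Let $B^0\Subset B$ be concentric good
balls, let $V$ be a component of $f^{-n}(B)$, and let $h$ be a bounded
holomorphic function on $V$. Then $h$ is a root of a monic polynomial of
degree at most $q$ whose coefficients are bounded holomorphic functions on
$B$. By the H\"older continuity of roots, every connected
$E\subseteq V\cap f^{-n}(B^0)$ satisfies
\begin{equation}\label{eq:holder}
\diam h(E)\leq C\,\diam h(V)\,\bigl(\diam f^n(E)\bigr)^{1/q},
\end{equation}
where $C$ depends only on $B^0$, $B$ and $q$.

Let $F$ be a homogeneous lift of $f$ and let
$\cG=\lim d^{-n}\log\|F^n\|$ be its Green function. Then
$\cG\circ F=d\,\cG$, and $u=\log\|\cdot\|-\cG$ descends to a continuous
function on $\PP^N$. Let $s\colon B\to\CC^{N+1}$ be the standard lift in
the chart of $B$. The solutions $\tilde z$ of $F^n(\tilde z)=s(f^n(z))$
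above points $z\in V$ form an unramified cover of $V$. Each of its
components has one point over the centre of $B$, so it is the graph of a
holomorphic lift $z\mapsto\tilde z$. Since
$\cG(\tilde z)=d^{-n}\cG(s(f^n z))$, these lifts take values in a compact
subset of $\CC^{N+1}\smallsetminus\{0\}$ independent of $n$ and $V$.
Applying~\eqref{eq:holder} to their coordinates, for finitely many balls
$B^0$ covering $\PP^N$, gives
\begin{equation}\label{eq:stability}
\diam E\leq C\bigl(\diam f^n(E)\bigr)^{1/q}
\quad\text{for all $n$ and all connected $E$.}
\end{equation}
Choose $\delta_0$ so that every set of diameter at most $\delta_0$ lies in
one of these balls $B^0$.

\emph{Step 1: limits of inverse branches.} The sets
$\{(f^n(z),\tilde z):z\in V\}$ are bounded analytic covers of $B$ with at
most $q$ sheets. Any sequence of them with $n\to\infty$ has a subsequence
converging to such a cover $\widetilde Y$ \cite{Chi89}, and
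$\widetilde Y\subseteq B\times\{\cG=0\}$. Call its image $Y$ in
$B\times\PP^N$ a \emph{limit} over $B$. We claim that the analytic set
$A(Y)=\{z\in B:(z,z)\in Y\}$ is always discrete.

Let $Z$ be the set of points that are non-isolated in some $A(Y)$, and let
$z\in Z$. Let $B'$ be any good ball containing $z$. Over a small ball about
$z$, each $V$ splits into at most $q$ components, so $Y$ is contained there
in a union of at most $q$ limits over $B'$. We may therefore assume that
$B$ belongs to the finite cover of Step~0 and that $z\in B^0$. Let $A$ be a
positive-dimensional irreducible component of $A(Y)$ through $z$. Then
$A\subseteq Z$.

Choose an irreducible analytic subset of $\widetilde Y$ that is a finite
cover of $\{(a,a):a\in A\}$. On it $u(a)=\log\|\tilde a\|$, so
$u(a)-c|a-z|^2$ is plurisubharmonic there, for a constant $c>0$ depending
only on the finite cover of $\PP^N$. By the maximum principle there is
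$z'\in A$ with $u(z')\geq u(z)+c'$, where $c'>0$ is independent of $z$. As
$z'\in Z$ and $u$ is bounded, $Z$ must be empty.

\emph{Step 2: the diameters tend to zero.} Let $a_n$ be the supremum of
$\diam E$ over connected $E$ with $\diam f^n(E)\leq\delta_0$, and suppose
that $a_n\not\to0$. By~\eqref{eq:stability}, if $\diam E$ is bounded below,
then so are the diameters of all forward images of $E$. K\"onig's lemma
then gives a pair $B^0\Subset B$ and components $V_n$ of $f^{-n}(B)$ with
$f(V_{n+1})=V_n$ and
\begin{equation}\label{eq:large}
\inf_n\diam\bigl(V_n\cap f^{-n}(B^0)\bigr)>0 .
\end{equation}
Let $g_0$ be the universal covering map of $B\smallsetminus D$, and choose
lifts $g_n$ into $V_n$ with $f\circ g_{n+1}=g_n$. By Step~0 they form a
normal family. Choose $n_j$ with $g_{n_j}\to g$ and
$n_{j+1}-n_j\to\infty$. Since
$f^{n_{j+1}-n_j}\circ g_{n_{j+1}}=g_{n_j}$, the image under $g$ of a small
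ball lies in $A(Y)$ for some limit $Y$. By Step~1, $g$ is a constant $p$.

Fix $b\in B\smallsetminus D$. As $\pi_1(B\smallsetminus D)$ is finitely
generated and the degrees are at most $q$, there is a finite subset of the
universal cover, independent of $n$, that $g_n$ maps onto the fibre of
$V_n$ over $b$. So the fibres of $V_{n_j}$ over $b$ converge to $p$.
By~\eqref{eq:stability}, applied to lifts of short segments, the
convergence is uniform over $B^0$. This contradicts~\eqref{eq:large}.

\emph{Step 3: the rate.} Take a new finite cover by pairs $B^0\Subset B$
with $\diam B\leq\delta_0$. For $n$ large, each component of $f^{-n}(B)$
has diameter at most $a_n$ and so lies in a chart. If
$\diam f^{n+k}(E)\leq\delta_0$ and $k$ is large, then $f^n(E)$ has diameter
at most $a_k$ and lies in some $B^0$. Applying~\eqref{eq:holder} to the
coordinates of the chart gives $a_{n+k}\leq Ca_na_k^{1/q}$. For a suitable
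fixed $k$ this is at most $a_n/2$.
\end{proof}

We now fix the paths $\lambda_b$. Choose finitely many concentric good
balls $B_i\Subset B_i'$, with $\diam B_i'\leq\delta_0$, such that the $B_i$
cover $\PP^N$. Choose $\delta\in(0,\delta_0)$ so that every set of diameter
at most $3\delta$ lies in some $B_i$, and the $\delta$-neighbourhood of
$B_i$ lies in $B_i'$. Triangulate $\PP^N$ with mesh less than $\delta$,
with $D$ a subcomplex and $o$ in an open top-dimensional simplex. Then $U$
is a finite disjoint union of open simplices. Join $o$ to one point of each
of them by a fixed path in $U$, and let $\lambda_b$ be that path followed
by a path to $b$ inside the simplex. Put
\[
S=\{\cl{\beta}:\beta\text{ is a path in $U$ of diameter at most }\delta\}.
\]

Recall that $G$ is \emph{contracting} if, for some $n$, sections at level
$n$ satisfy $\bigl|g|_x\bigr|\leq|g|/2+C$ in a word metric
\cite[\S2.11]{Nek05}.

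\begin{lemma}[Generators]
\label{lem:generators}
The set $S$ is a finite symmetric generating set of $G$. The subgroup $G'$
has finite index, and $G$ is contracting.
\end{lemma}

\begin{proof}
Subdividing loops shows that $S$ generates. The group
$\pi_1(B_i\smallsetminus D)$ is finitely generated and all its orbits on
the tree have size at most $q$, so its image in $G$ is finite. A path of
diameter at most $\delta$ lies in some $B_i$, together with the simplices
of its endpoints. Hence $S$ is finite. Meridians have finite order in $G$
for the same reason, and finitely many of them generate $G$, so $G/G'$ is
finite.

By Lemma~\ref{lem:shrinking}, for $n$ large every lift by $f^n$ of fixed
loops representing the elements of $S$ has diameter at most $\delta/2$.
Then $\bigl|g|_x\bigr|\leq\lceil|g|/2\rceil$ for all $x\in T_n$.
\end{proof}

\begin{lemma}[Recovering the group]
\label{lem:recover}
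Suppose that $f$ is separating. Let $K$ be a subgroup of finite index in
$G$ and let $c\geq0$. Then $\psi(K^{(c)})=G$ for some restriction $\psi$.
\end{lemma}

\begin{proof}
First let $c=0$. We may assume that $K$ is normal. For $x\in T_r$, the
sections at $x$ of the elements of $K\cap\Stab(x)$ form a normal subgroup
$K_1$ of $G$, which by transitivity does not depend on $x$. There are
surjections
\[
\Stab(x)/(K\cap\Stab(x))\longrightarrow G/K_1 ,
\]
so $[G:K_1]\leq[G:K]$. Suppose that equality holds, so that all these maps
are injective. Let $H$ be a component of $D$. By
Definition~\ref{def:separating}\eqref{sep:all} there are $x,x'\in T_r$ and
$g$ fixing both, such that $g|_x$ is a meridian of $H$ and $g|_{x'}=1$.
Injectivity at $x'$ gives $g\in K$, and so $g|_x\in K_1$. As $H$ was
arbitrary, $K_1=G$. Thus passing from $K$ to $K_1$ lowers the index unless
it is already one, and we conclude by induction on the index.

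If $\psi(K^{(c)})=G$, then $\psi(K^{(c+1)})\supseteq G'$. Since $G'$ has
finite index, composing with a further restriction gives the statement for
$c+1$.
\end{proof}

%% -------------------------------------------------------
\section{The bounding theorem}
\label{sec:bounding}
%% -------------------------------------------------------

For a word $h=s_l\cdots s_1$ in $S$, a vertex $y\in T_m$ and a function
$\rho\colon T_m\to[0,\infty)$, put
\[
\cost_\rho(h,y)=\sum_{k=0}^{l-1}\rho(s_k\cdots s_1y).
\]
This is the $\rho$-length of the path that $h$ traces from $y$ in the
Schreier graph.

\begin{theorem}[Bounding theorem]
\label{thm:bounding}
Suppose that $N\geq2$ and that $f$ is separating with bounded ramification.
Let $\eta>0$ and let $m$ be sufficiently large. Then for every
$\rho\colon T_m\to[0,\infty)$ with $\sum\rho^2\leq1$ there are a vertex
$y\in T_m$, a restriction $\psi$, and words $h_s$ in $S$, one for each
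$s\in S$, such that
\[
h_s\in\Rist(y),\qquad \psi(h_s|_y)=s,\qquad \cost_\rho(h_s,y)\leq\eta .
\]
\end{theorem}

\begin{proof}
Let $r$ be as in Definition~\ref{def:separating}, put $n=m+r-1$, and extend
$\rho$ to $T_n$ by its value at the ancestor in $T_m$. Below, $C$ denotes
constants that may depend on $f$ and on fixed elements of $\pi$ or $G$. They
never depend on $m$, on $\rho$, or on a vertex or level of the tree. For
example, $\sum_{T_n}\rho^2\leq C$.

\emph{Step 0: from words to paths.} For $z\in U_n$, let $v(z)\in T_n$ be the
initial point of the lift of $\lambda_{f^n(z)}$ that ends at $z$. A path
$\alpha$ in $U_n$ from $z$ to $z'$ defines two elements of $G$, namely
$\cl{\alpha}$ and
\[
[\alpha]=\cl{f^n\circ\alpha},
\]
and $[\alpha]$ takes $v(z)$ to $v(z')$. There is a restriction at $v(z)$
that takes $[\alpha]$ to $\cl{\alpha}$ for every loop $\alpha$ at $z$.

For a component $V$ of some $f^{-n}(B_i)$, let $\rho(V)$ be the maximum of
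$\rho\circ v$ on $V\cap U_n$, and put $w(z)=\max_{V\ni z}\rho(V)$. A fibre of
$v$ consists of one lift of each simplex of $U$. Each component of
$f^{-n}(B_i')$ contains only one component of $f^{-n}(B_i)$, so such a lift
meets at most one $V$ for each $i$. Hence
\begin{equation}\label{eq:sumV}
\sum_V\rho(V)^2\leq C .
\end{equation}
For a piecewise smooth path put
$\|\alpha\|=\int w(\alpha(t))\,|(f^n\circ\alpha)'(t)|\,dt$.

Cut $\alpha$ at points $z=z_0,z_1,\dots,z_l$ into arcs whose images under
$f^n$ have length $\delta$, except that the last may be shorter. This writes
$[\alpha]$ as a word in $S$ whose path from $v(z)$ is
$v(z_0),\dots,v(z_l)$. Each arc lies in a single $V$, so along it $w$ is at
least the value of $\rho\circ v$ at either endpoint. Therefore
\begin{equation}\label{eq:cost}
\cost_\rho([\alpha],v(z))\leq\rho(v(z))+\|\alpha\|/\delta ,
\end{equation}
and $\rho(v(z))\leq\|\alpha\|/\delta$ whenever $f^n\circ\alpha$ has length at
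least $\delta$.

\emph{Step 1: the area is small.} Put $\Omega=(f^n)^*\omega$. Let $V$ be as
above and let $V'$ be the component of $f^{-n}(B_i')$ containing it. By
Lemma~\ref{lem:shrinking} we may write $\omega=dd^c\phi$ on $V'$ with
$|\phi|\leq C\theta^n$. If $\chi\geq0$ is a fixed smooth function with
compact support in $B_i'$, then $\pm dd^c(\chi\circ f^n)\leq C\Omega$. For
$1\leq a<N$, integration by parts gives
\[
\int_{V'}(\chi\circ f^n)\,\Omega^a\wedge\omega^{N-a}
\leq C\theta^n\int_{V'\cap f^{-n}(\operatorname{supp}\chi)}
\Omega^{a+1}\wedge\omega^{N-a-1}.
\]
Apply this $N-1$ times, with nested cutoff functions, and use
$\int_{V'}\Omega^N\leq q$. Since $N-1\geq1$ we obtain
$\int_V\Omega\wedge\omega^{N-1}\leq C\theta^n$. With~\eqref{eq:sumV} this
gives
\begin{equation}\label{eq:area}
\int_{\PP^N}w^2\,\Omega\wedge\omega^{N-1}\leq C\theta^n .
\end{equation}

\emph{Step 2: a line carrying short loops.} Put
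$\eta_n=\sqrt n\,\theta^{n/2}$, and call a path in $U_n$ \emph{short} if
$\|\alpha\|\leq C\eta_n$. We find a point $z\in U_n$ in the simplex of $o$,
so that $\pi_1(U,z)=\pi$, with the following properties.
\begin{enumerate}
\item[(a)] The group $\pi_1(U_n,z)$ is generated by short loops, every
component of $f^{-n}(D)$ has a short meridian at $z$, and
$\rho(v(z))\leq C\eta_n$.
\item[(b)] Each fixed $\gamma\in\pi$ is the class of a short loop at $z$. If
$\gamma$ is a meridian of a component $H$ of $D$, the loop can be taken to be
a meridian of $H$ in $U_n$.
\end{enumerate}

Fix a line $\ell_0$ through $o$ that meets $D$ transversally at smooth
points, and a small neighbourhood $\mathcal O$ of the identity in the unitary
group. By Crofton's formula, the left side of~\eqref{eq:area} is the average
of $\int_{A\ell_0}w^2\Omega$ over all unitary $A$. So there is
$A\in\mathcal O$ such that the line $\ell=A\ell_0$ meets $f^{-n}(D)$
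transversally at smooth points and $\int_\ell w^2\Omega\leq C\theta^n$.

Let $\Delta$ be a fixed round disc in $\ell_0$, with coordinate $\zeta$. On
$A\Delta$ the length element of $\|\cdot\|$ is $\sigma(\zeta)|d\zeta|$, where
$\int_\Delta\sigma^2\leq C\theta^n$ and $\sigma\leq CL^n$, with $L\geq1$ a
Lipschitz constant of $f$. For $a,b\in\Delta$, the average over
$c\in\Delta$ of the length of the broken line $[a,c]\cup[c,b]$ is at most
\[
C\int_\Delta\sigma(\zeta)
\Bigl(\frac1{|\zeta-a|}+\frac1{|\zeta-b|}\Bigr).
\]
Within distance $(\theta/L)^n$ of each pole use the bound on $\sigma$, and
elsewhere use the Cauchy--Schwarz inequality. The integral is then at most
$C\eta_n$. Thus any two points of $A\Delta\cap U_n$ are joined by a short
path in $A\Delta\cap U_n$.

Covering $\ell_0$ by finitely many discs, we see that any two points of
$\ell\cap U_n$ are joined by a short path in $\ell\cap U_n$. Take
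$z\in\ell\cap U_n$ near $Ao$. Any loop in $\ell\cap U_n$ can be cut into short
arcs whose endpoints are joined to $z$ by short paths. So short loops generate
$\pi_1(\ell\cap U_n,z)$, which maps onto $\pi_1(U_n,z)$. A short path followed
by a tiny circle gives a short meridian at each point of
$\ell\cap f^{-n}(D)$. The projective curve $f^n(\ell)$ lies in no $B_i$, so
some short path from $z$ has image of length at least $\delta$, and
$\rho(v(z))\leq C\eta_n$ by Step~0. This proves~(a).

By taking products and conjugates, it suffices to prove~(b) for a finite
generating set of $\pi$ consisting of meridians drawn in $\ell_0$, with at
least one for each component of $D$. Cover the tail of such a meridian by a
chain of discs whose closures miss $D$, followed by a disc whose closure meets
$D$ only at its centre. These properties persist under $A$ if $\mathcal O$ is
small, except that the point of $D$ may move slightly off centre. Replace the
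tail, disc by disc, by short paths, and finish with a tiny circle. The last
punctured disc has abelian fundamental group, so the class in $\pi$ is
unchanged.

\emph{Step 3: avoiding one vertex.} Let $y_j\in T_j$ be the ancestor of
$v(z)$, and put $y=y_m$. For $0\leq j<m$ let $X_j\subseteq T_{j+r}$ be the set
of descendants of $y_j$ that do not descend from $y_{j+1}$, where a vertex
counts as its own descendant. It has fewer than $d^{Nr}$ elements and is
preserved by $[\alpha]$ for every loop $\alpha$ at $z$. For $x\in X_j$ let
\[
P_x=\{\alpha\in\pi_1(U_n,z):[\alpha]x=x,\ [\alpha]|_x=1\}.
\]
We claim that each fixed $g\in G'$ equals $\cl{\alpha}$ for some short
$\alpha\in P_x$.

Put $k=n-j-r$, and let $z'$ be the endpoint of the lift of $\lambda_{f^n(z)}$
by $f^{j+r}$ that starts at $x$. Then $(f^k(z),z')$ lies in a deck
correspondence $W$ of depth $r$. The group $\pi_1(U_n,z)$ acts through $f^k$
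on the fibre $\Phi$ of $W$ over $f^k(z)$. Say that $\alpha$ is \emph{trivial
at} a point of $\Phi$ if the lift of $f^k\circ\alpha$ from that point is closed
and its second coordinate is null-homotopic in $U$. If $\alpha$ is trivial at
$z'$, then $\alpha\in P_x$.

Let $\mathcal N$ be the kernel of $\pi_1(U_n,z)\to\pi$. A loop in $U_r$ at
$f^k(z)$ that is null-homotopic in $U$ can be perturbed into $U_{j+r}$. Its
lift by $f^k$ from $z$ is then a loop in $U_n$ that is null-homotopic in
$U_k\subseteq U$. Since $W$ is primitive, $\mathcal N$ is therefore transitive
on $\Phi$. By~(a), $\mathcal N$ is normally generated by short meridians in a
group generated by short loops. The group $\Sym(\Phi)$ has bounded order, so
each element of the image of $\mathcal N$ in it comes from a product of
boundedly many such meridians or their inverses, each conjugated by a product
of boundedly many short loops. Hence any point of $\Phi$ is taken to any other
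by a short element of $\mathcal N$.

Now let $H$ be a component of $D$ such that $W$ moves $f^k(H)$, and let
$\gamma\in\pi$ be a fixed meridian of $H$. Some meridian of $H$ in $U_n$ is
trivial at some point of $\Phi$, because $f^k$ maps a suitable transverse disc
into the domain of the map in Definition~\ref{def:deck}. By conjugacy, the
short meridian $\alpha_0$ of class $\gamma$ given by~(b) is also trivial at
some point $z''\in\Phi$. Choose a short $\nu\in\mathcal N$ taking $z'$ to
$z''$. Then $\nu^{-1}\alpha_0\nu$ is short, lies in $P_x$, and has class
$\gamma$.

By Definition~\ref{def:separating}\eqref{sep:abelian}, the meridians of these
components $H$ generate a subgroup containing $\pi'$. Only finitely many sets
of components can occur, so the constants are uniform. This proves the claim.

\emph{Step 4: avoiding one level.} The subgroup
$R_j=\bigcap_{x\in X_j}P_x$ is normal in $\pi_1(U_n,z)$. Write $G'$ as a
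quotient of a finitely generated free group. Let $K$ be the image of the
intersection of the kernels of all homomorphisms from that free group to
$\Sym(d^{Nr})$. Then $K$ has finite index in $G$. Substituting the loops of
Step~3 for the free generators, we see that each fixed $g\in K$ is
$\cl{\alpha}$ for a short $\alpha\in P_x$ such that $[\alpha]$ fixes $X_j$
pointwise.

In the group of loops that fix $X_j$ pointwise, each $P_x$ cuts out a normal
subgroup. A commutator of elements of two normal subgroups lies in both. Choose
$c$ with $2^c\geq d^{Nr}$. An element of $K^{(c)}$ is a product of $c$-fold
nested commutators, each having $2^c$ entries in $K$. Realize the entries by
the loops just found, using every $x\in X_j$ at least once in each nested
commutator. We conclude that each fixed $g\in K^{(c)}$ is $\cl{\alpha}$ for a
short $\alpha\in R_j$.

\emph{Step 5: avoiding all levels.} By Lemma~\ref{lem:recover} there is a
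restriction $\psi_0$ with $\psi_0(K^{(c+1)})=G$. Choose a finite set
$E\subseteq K^{(c)}$ such that every element of $S$ is the image under
$\psi_0$ of a product of commutators of elements of $E$. As $S$ generates $G$,
there is $b$ such that every element of $S\cup E$ is the image of a product of
at most $b$ such commutators. None of these choices depends on $m$ or $\rho$.

We claim that for every $i\geq0$, every set $J\subseteq\{0,\dots,m-1\}$ with
at most $2^i$ elements, and every $e\in E$, there is a loop $\alpha$ with
\[
\alpha\in\bigcap_{j\in J}R_j,\qquad
\psi_0^i(\cl{\alpha})=e,\qquad
\|\alpha\|\leq C(4b)^i\eta_n ,
\]
where $C$ is independent of $i$, and that for $i\geq1$ the same holds for
$e\in S$. The case $i=0$ is Step~4. For the inductive step, write
$J=J_1\cup J_2$ with $|J_1|,|J_2|\leq2^i$, and write
$e=\psi_0\bigl(\prod_t[e_t,e_t']\bigr)$ with at most $b$ factors. Take loops
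$\alpha_t$ for $(J_1,e_t)$ and $\alpha_t'$ for $(J_2,e_t')$. Since the $R_j$
are normal, the product of the commutators of $\alpha_t$ and $\alpha_t'$ has
the required properties.

Apply the claim with $J=\{0,\dots,m-1\}$, $i=\lceil\log_2m\rceil$ and
$e=s\in S$, and let $h_s$ be the word for $[\alpha]$ from Step~0. A vertex of
level at least $n$ that does not descend from $y$ descends from a point of some
$X_j$, so $h_s\in\Rist(y)$. By Step~0 there is a restriction $\psi$,
independent of $s$, with $\psi(h_s|_y)=\psi_0^i(\cl{\alpha})=s$. Finally,
\eqref{eq:cost} and~(a) give
\[
\cost_\rho(h_s,y)\leq C\,m^{\log_2(4b)}\sqrt n\,\theta^{n/2},
\]
which is at most $\eta$ for $m$ large.
\end{proof}

%% -------------------------------------------------------
\section{Almost invariant measures}
\label{sec:measures}
%% -------------------------------------------------------

For a finitely supported probability measure $P$ on a $G$-set, put
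\[
\cE(P)=\sum_{s\in S}\bigl\|s\sqrt P-\sqrt P\bigr\|_2^2 .
\]
If $G$ is amenable, then uniform measures on F\o lner sets in $G$ make
$\cE(P)$ arbitrarily small. We use two standard facts. The distance
$\|\sqrt P-\sqrt{P'}\|_2$ does not increase when both measures are pushed
forward by a map, and $\|P-P'\|_1\leq2\|\sqrt P-\sqrt{P'}\|_2$.

\begin{theorem}
\label{thm:halving}
Under the hypotheses of Theorem~\ref{thm:bounding} there is
$\varepsilon_0>0$ with the following property. For every finitely supported
probability measure $P$ on $G$ with $\cE(P)\leq\varepsilon_0$, there is another
one, $P'$, with
\[
\cE(P')\leq\tfrac12\cE(P),\qquad
|\operatorname{supp}P'|\leq|\operatorname{supp}P| .
\]
\end{theorem}

\begin{proof}
Fix $m$ as in Theorem~\ref{thm:bounding} for $\eta=(8|S|)^{-1/2}$, and write
$T_m=\{x_1,\dots,x_Q\}$. Put $\varepsilon=\cE(P)$, which is positive because
$G$ is infinite.

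\emph{Step 1: revealing the sections.} For $0\leq i\leq Q$ let $G_i$ be the
subgroup of elements that fix $T_m$ pointwise and have trivial sections at
$x_1,\dots,x_i$. The coset $gG_i$ records exactly the action of $g$ on $T_m$
and the sections $g|_{x_1},\dots,g|_{x_i}$. Let $P_i$ be the image of $P$ on
$G/G_i$. Since $G_Q=1$, we have $P_Q=P$.

For $c=gG_{i-1}$ put $y(c)=gx_i$. If $P_{i-1}(c)>0$, let
$\kappa(c)\in\ell^2(G)$ be the square root of the conditional law of the
section at $x_i$, given $c$. It is a unit vector whose support is no larger
than that of $P$. Since $(sg)|_{x_i}=s|_{y(c)}\,g|_{x_i}$, we have
\[
\bigl\langle s\sqrt{P_i},\sqrt{P_i}\bigr\rangle
=\sum_c\sqrt{P_{i-1}(c)P_{i-1}(sc)}\,
\bigl\langle s|_{y(c)}\kappa(c),\kappa(sc)\bigr\rangle .
\]
Therefore
\begin{equation}\label{eq:chain}
\cE(P_i)-\cE(P_{i-1})
=\sum_{s\in S}\sum_c\sqrt{P_{i-1}(c)P_{i-1}(sc)}\,
\bigl\|s|_{y(c)}\kappa(c)-\kappa(sc)\bigr\|^2 .
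\end{equation}
These $Q$ increments add up to at most $\varepsilon$. Fix an $i$ for which the
increment is at most $\varepsilon/Q$. Define $\rho\geq0$ on $T_m$ by letting
$(\varepsilon/Q)\rho(y)^2$ be the sum of the terms of~\eqref{eq:chain} with
$y(c)=y$. Then $\sum\rho^2\leq1$.

\emph{Step 2: following a word.} Apply Theorem~\ref{thm:bounding} to the
function $\bigl((\rho^2+1/Q)/2\bigr)^{1/2}$. We obtain $y$, $\psi$ and words
$h_s$ such that $\cost_\rho(h_s,y)\leq\sqrt2\,\eta$ and each $h_s$ has at most
$\sqrt{2Q}\,\eta$ letters.

For $c$ with $y(c)=y$, let $\mu(c)$ be the minimum of $P_{i-1}(pc)$ over all
final segments $p=s_k\cdots s_1$, $k\geq0$, of the words $h_s$. These segments
are bounded in number and in length in terms of $Q$ and $S$, and
$\|pP-P\|_1\leq2|p|\sqrt\varepsilon$ for every word $p$. By transitivity on
$T_m$, the same inequality shows that $\sum_{y(c)=y}P_{i-1}(c)$ is close to
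$1/Q$ when $\varepsilon$ is small. So if $\varepsilon_0$ is small enough in
terms of $Q$ and $S$, then
\begin{equation}\label{eq:mass}
\sum_{y(c)=y}\mu(c)\geq\frac1{2Q}.
\end{equation}

Let $h=h_s=s_l\cdots s_1$, and let $c=gG_{i-1}$ have $y(c)=y$ and $\mu(c)>0$.
The element $h$ fixes $T_m$ pointwise and has trivial sections away from $y$,
while $gx_k\neq y$ for $k<i$. Hence $hc=c$. Put $c_k=s_k\cdots s_1c$ and
$v_k=s_k\cdots s_1y$. By the product rule for sections and the triangle
inequality,
\[
\bigl\|h|_y\,\kappa(c)-\kappa(c)\bigr\|
\leq\sum_{k=1}^{l}
\bigl\|s_k|_{v_{k-1}}\kappa(c_{k-1})-\kappa(c_k)\bigr\| .
\]
Take the norm of both sides in $\ell^2(\mu)$. The map $c\mapsto c_{k-1}$ is
injective, $y(c_{k-1})=v_{k-1}$, and
$\mu(c)\leq\sqrt{P_{i-1}(c_{k-1})P_{i-1}(c_k)}$. So the $k$th term has norm at
most $\sqrt{\varepsilon/Q}\,\rho(v_{k-1})$. Squaring and summing over $s$
gives
\[
\sum_{y(c)=y}\mu(c)\sum_{s\in S}
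\bigl\|h_s|_y\,\kappa(c)-\kappa(c)\bigr\|^2
\leq2|S|\eta^2\,\frac{\varepsilon}{Q}=\frac{\varepsilon}{4Q}.
\]

\emph{Step 3: conclusion.} By~\eqref{eq:mass} there is a $c$ with $\mu(c)>0$
for which the inner sum is at most $\varepsilon/2$. Using representatives for
the right cosets of the domain of $\psi$, choose a map $\Psi\colon G\to G$ with
$\Psi(hg)=\psi(h)\Psi(g)$ for all $h$ in that domain. Let $P'$ be the image of
the probability measure $\kappa(c)^2$ under $\Psi$. Since $\psi(h_s|_y)=s$, we
get $\cE(P')\leq\varepsilon/2$. The support of $P'$ is no larger than that of
$\kappa(c)$.
\end{proof}

%% -------------------------------------------------------
\section{The general case}
\label{sec:general}
%% -------------------------------------------------------

\begin{theorem}
\label{thm:general}
Let $N\geq2$, and let $f$ be a separating PCF endomorphism of $\PP^N$ with
bounded ramification. Then $\IMG(f)$ is not amenable. It is contracting and
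contains no non-abelian free subgroup.
\end{theorem}

\begin{proof}
Let $P$ be a probability measure on $G$ supported on at most $t$ points. Then
$\sqrt P\geq t^{-1/2}$ at some point. As $G$ is infinite, a path with at most
$t$ edges in the Cayley graph leads from that point out of the support. Along
one of its edges $\sqrt P$ changes by at least $t^{-3/2}$, so
$\cE(P)\geq t^{-3}$.

If $G$ were amenable, there would be a finitely supported $P$ with
$\cE(P)\leq\varepsilon_0$. Repeated use of Theorem~\ref{thm:halving} would
make $\cE$ arbitrarily small without enlarging the support, contrary to this
bound. So $G$ is not amenable.

The group is contracting by Lemma~\ref{lem:generators}, and a contracting
group acting faithfully on its tree has no non-abelian free subgroup
\cite{Nek10}.
\end{proof}

\begin{corollary}
\label{cor:dupont}
For even $d\geq2$, the group $\IMG(\varphi_d)$ is amenable if and only if
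$d=2$.
\end{corollary}

\begin{proof}
For $d=2$ see Example~\ref{ex:lattes}. For $d\geq4$ combine
Proposition~\ref{prop:dupont} with Theorem~\ref{thm:general}.
\end{proof}

\begin{corollary}
\label{cor:all-N}
For every $N\geq2$ and every even $d\geq4$ there is a PCF endomorphism of
$\PP^N$ of degree $d$, defined over $\mathbb{Q}$, whose iterated monodromy
group is not amenable.
\end{corollary}

\begin{proof}
In the notation of Proposition~\ref{prop:dupont}, take
$g=[u_0^d:u_1^d:u_2^d:x_3^d:\dots:x_N^d]$. Its postcritical divisor is the
union of the cone over $D$ and the hyperplanes $V(x_i)$, $i\geq3$. The
complement is $U\times(\CC^\times)^{N-2}$. The projection to $U$ semiconjugates
$g$ to $\varphi_d$, and it is onto on fundamental groups and on every level of
the trees. So $\IMG(\varphi_d)$ is a quotient of $\IMG(g)$.
\end{proof}

\begin{corollary}
\label{cor:normal}
Under the hypotheses of Theorem~\ref{thm:general}, every rigid stabilizer and
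every nontrivial normal subgroup of $\IMG(f)$ is non-amenable.
\end{corollary}

\begin{proof}
The words $h_s$ of Theorem~\ref{thm:bounding} generate a subgroup of $\Rist(y)$
that maps onto $G$. This holds at all deep levels, so by transitivity every
rigid stabilizer is non-amenable. If a normal subgroup contains an element $g$
that moves a vertex $x$, then it contains $\Rist(x)'$, as one sees by forming
the commutators $[[g,a],b]$ with $a,b\in\Rist(x)$. The derived subgroup of a
non-amenable group is non-amenable.
\end{proof}

\end{document}
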